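\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The weakly coupled skew-shift]{Positive Lyapunov exponents at all energies for weakly coupled skew-shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schr\"odinger operator with potential $2\lambda\cos 2\pi\bigl(x+ny+\binom n2\omega\bigr)$ is conjectured to have a positive Lyapunov exponent at every energy, however small $\lambda>0$ is. We prove this for small frequencies $\omega$ with Diophantine reciprocal and for couplings of order $\sqrt\omega$. In particular, for every sufficiently small $\lambda$ there is a set of frequencies of positive measure for which the exponent is at least a constant times $\lambda^2$ on the whole real line.
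\end{abstract}
\maketitle

\section{Introduction}
The skew-shift Schr\"odinger operator acts on $\ell^2(\Z)$ by
\[
(Hu)_n=u_{n+1}+u_{n-1}+V_nu_n,\qquad V_n=2\lambda\cos 2\pi\Bigl(x+ny+\tbinom n2\omega\Bigr),
\]
where $\lambda>0$ and $\omega$ is irrational. Its Lyapunov exponent is
\[
L(E)=\lim_{n\to\infty}\frac1n\log\|A_n\cdots A_1\|,\qquad A_n=\mat{E-V_n}{-1}{1}{0};
\]
the limit exists and has the same value for almost all $(x,y)$. Herman~\cite{He} proved $L(E)\ge\log\lambda$, which gives positivity for $\lambda>1$. Without the quadratic term this threshold is sharp: for $\lambda\le1$ the exponent of the almost Mathieu operator vanishes on the spectrum. With the quadratic term, it is conjectured that
\begin{equation}\label{conj}
L(E)>0\quad\text{for all }E\in\R
\end{equation}
for every $\lambda>0$. See Griniasty and Fishman~\cite{GF}, Bourgain~\cite[Chapter 15]{B3}, and Han, Lemm and Schlag~\cite{HLS2}.

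Bourgain, Goldstein and Schlag~\cite{BGS} proved localization for large $\lambda$. Han, Lemm and Schlag~\cite{HLS1} made their method effective. For the golden mean and $1/2\le\lambda\le1$ they reduced~\eqref{conj} to three unverified conditions at a finite scale. For small coupling, the result closest to ours is the following one from~\cite{B1}.

\begin{thmA}[Bourgain]
Let $\eta>0$. If $\lambda$ is sufficiently small, and $\omega$ is sufficiently small in terms of $\lambda$, then $L(E)>0$ for all $E\in[-2,2]$ outside a set of measure at most $\eta$.
\end{thmA}

Bourgain~\cite{B2} also obtained some point spectrum at small coupling. Kr\"uger treated skew-shifts on tori of higher dimension~\cite{K1} and a modified potential~\cite{K2}. Recently, localization at all couplings was proved by Shi and Wen~\cite{SW} for the tangent potential, and by Jian, Shi and Yan~\cite{JSY} for monotone potentials with a jump. These two proofs do not apply to the cosine. To our knowledge, it has remained open whether~\eqref{conj} holds for any frequency at all when $\lambda$ is small.

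We answer this question for every sufficiently small $\lambda$. We do not prove the full conjecture, since our frequencies depend on the coupling: they are of size $\lambda^2$.

As in~\cite{B1}, we replace the quadratic phase by its tangent on short intervals. The slope of the tangent runs once around the circle in $1/\omega$ steps, and we call this a \emph{sweep}. Transfer matrices grow while $E$ lies in a gap of the operator with frozen slope. The difficulty is that the growth in one gap may be cancelled in another. Removing a set of energies avoids this difficulty, so we need a different argument.

Our argument is topological. As $x$ runs around the circle, the expanding directions of two neighbouring gaps have different degrees. Hence there is one $x$ without cancellation. The growth rates do not increase when $x$ becomes complex, so the maximum principle extends the conclusion from one $x$ to most $x$. The band centre and the band edges need further arguments, because there the gaps degenerate or have equal degrees.

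Two other ideas that we use come from the quasi-periodic theory. Passing to the transfer matrix over one slow period is familiar from the work of Fedotov and Klopp~\cite{FK}. Independence of the growth rate from $\im x$ is Avila's notion of regularity~\cite{Av}.

For a real number $t$ we write $\|t\|=\dist(t,\Z)$. The relation $f\ll g$ means $|f|\le Cg$. Measures on tori are normalized.

\section{Main results}
For $\delta>0$ let $\mathcal D_\delta$ be the set of $\omega>0$ such that
\[
\|k/\omega\|\ge\frac{\delta}{k(1+\log k)^2}\qquad\text{for all integers }k\ge1.
\]

\begin{thm}\label{main}
For every $\delta>0$ there are $c,C_0>0$ with the following property. For every $C_1>C_0$ there is $\omega_0>0$ such that, if $\omega\in\mathcal D_\delta$, $\omega<\omega_0$ and $C_0\omega\le\lambda^2\le C_1\omega$, then
\[
L(E)\ge c\lambda\sqrt\omega\qquad\text{for all }E\in\R.
\]
\end{thm}

The order $\lambda\sqrt\omega$ is attained at $E=0$; see the end of Section~\ref{interior}.

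We deduce the theorem from a criterion that involves only two sweeps. Put $w=2\pi\omega$. After an affine change of the variables $(x,y)$ we have
\[
V_n=2\lambda\cos\theta_n,\qquad\theta_n=z+\tfrac12w(n+\zeta)^2.
\]
We allow complex $z$ and $\zeta$. Given $\sigma\in[0,2\pi]$, let $B_N(z,\zeta)$ be the ordered product of the $A_n$ with $\sigma\le w(n+\re\zeta)<\sigma+2\pi N$. It has period $2\pi$ in $z$ and period $1$ in $\zeta$. The skew-shift
\[
S(z,\zeta)=(z+2\pi\zeta-\pi/\omega,\ \zeta-1/\omega)
\]
preserves each $\theta_n$ modulo $2\pi$. Therefore $B_N=(B_1\circ S^{N-1})\cdots(B_1\circ S)B_1$.

\begin{prp}\label{criterion}
Consider a sequence of parameters $(\lambda,\omega,E,\sigma,\Lambda)$ with $\omega\in\mathcal D_\delta$, $|E|\le3$, $\lambda,\omega\to0$ and $\Lambda\to\infty$. Assume the following.
\begin{enumerate}
\item[(a)] $\log\|B_1\|\ll\Lambda$ uniformly for $|\im z|,|\im\zeta|\le1$.
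\item[(b)] On the real torus, the upper limit of the measure of the set $\{\log\|B_1\|<\eta\Lambda\}$ tends to $0$ as $\eta\to0$.
\item[(c)] On the real torus, $\Lambda^{-1}(\log\|B_1\|+\log\|B_1\circ S\|-\log\|B_2\|)\to0$ in measure.
\end{enumerate}
Then $L(E)=(1+o(1))\,\omega\int\log\|B_1\|\gg\omega\Lambda$.
\end{prp}

\section{Applications}
\subsection{Prescribed coupling}
\begin{cor}
There is $c>0$ such that, for every sufficiently small $\lambda>0$, the set of $\omega\in(0,1)$ with $\inf_{E\in\R}L(E)\ge c\lambda^2$ has measure at least $c\lambda^2$.
\end{cor}
\begin{proof}
The condition defining $\mathcal D_{1/8}$ is $1$-periodic in $1/\omega$ and removes at most half of each period. Apply Theorem~\ref{main} with $C_1=2C_0$ to those $\omega\in\mathcal D_{1/8}$ for which $C_0\lambda^{-2}\le1/\omega\le2C_0\lambda^{-2}$.
\end{proof}

The frequencies can be explicit. The numbers $\omega=1/(N+(\sqrt5-1)/2)$ with integers $N\ge1$ belong to $\mathcal D_{1/3}$. Hence~\eqref{conj} holds for them with $\lambda=\sqrt{2C_0/N}$, once $N$ is large.

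\subsection{Spectral measures}
\begin{cor}
Under the hypotheses of Theorem~\ref{main}, for almost every $(x,y)$ the spectral measures of $H$ are carried by a set of Hausdorff dimension zero.
\end{cor}
\begin{proof}
If the Lyapunov exponent of an ergodic Jacobi matrix is positive throughout an interval, then its spectral measures on that interval are almost surely carried by a set of capacity zero~\cite{Si}. Here the interval may contain the whole spectrum.
\end{proof}

\section{Proofs of the main results}
We first record two standard tools.

\begin{lem}\label{cartan}
\begin{enumerate}
\item[(i)] Let $v\le0$ be subharmonic and $2\pi$-periodic on $|\im z|<1$. Then $\int_0^{2\pi}|v(x+iy)|\,dx\ll|v(z_0)|$ whenever $|y|,|\im z_0|\le1/2$.
\item[(ii)] Let $v\le0$ be plurisubharmonic on $\{|z_1|,|z_2|<2\}$, and suppose that $v\ge-\eta$ at some point of $[-1,1]^2$. Then the subset of $[-1,1]^2$ where $v<-t$ has measure $\ll\exp(-c\sqrt{t/\eta})$.
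\end{enumerate}
\end{lem}
\begin{proof}
Let $v\le0$ be subharmonic on $|z|<2$, with $v(z_0)\ge-\eta$ for some $|z_0|\le1$. Cartan's estimate (see~\cite[Lecture 11]{Le}) bounds the measure of $\{x\in[-1,1]:v(x)<-t\}$ by $C\e^{-ct/\eta}$. A finite chain of discs gives (i). For (ii), apply the estimate in the first variable with threshold $\sqrt{\eta t}$, and then in the second with threshold $t$.
\end{proof}

The second tool is the avalanche principle of Goldstein and Schlag~\cite{GS}.

\begin{lem}\label{AP}
Let $M_1,\dots,M_n\in SL_2(\R)$ satisfy $\|M_j\|\ge\mu>n$ and
$\log\|M_j\|+\log\|M_{j+1}\|-\log\|M_{j+1}M_j\|<\frac12\log\mu$ for all $j$. Then
\[
\log\|M_n\cdots M_1\|=\sum_{j=1}^{n-1}\log\|M_{j+1}M_j\|-\sum_{j=2}^{n-1}\log\|M_j\|+O(n/\mu).
\]
\end{lem}

\subsection{Proof of Proposition~\ref{criterion}}
We use a variant of the induction on scales in~\cite{BGS}. Put $u_N=(N\Lambda)^{-1}\log\|B_N\|$, and let $L_N$ be its mean over the real torus. Then $L(E)=\omega\Lambda\lim_NL_N$. By (a), we have $0\le u_N\ll1$ on the tube $|\im z|+2\pi N|\im\zeta|\le1$. Implied constants in this subsection depend only on $\delta$ and the constant in (a).

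The function $u_N$ has jumps, which we remove as follows. Let $a_0=\sigma/w-\zeta$ and $b_0=a_0+N/\omega$. Define $N\Lambda f_N$ as the maximum of
\[
\log\|A_{b-1}\cdots A_a\|-\re(a-a_0)^2-\re(b-b_0)^2
\]
over integers $a,b$ within distance $10$ of $\re a_0,\re b_0$ respectively. Since $\|A_n\|\le5$, the maximum is attained within distance $3$. So $f_N$ is periodic and plurisubharmonic on the tube, and $f_N=u_N+O(1/N)$.

\begin{lem}\label{upper}
Let $N$ be large and $K\ge N^{60}$. If $|\im z|+2\pi K|\im\zeta|\le N^{-3}$, then $u_K(z,\zeta)\le L_N+O(1/N)$.
\end{lem}
\begin{proof}
Let $F$ be the convolution of $f_N$ with a smooth radial probability density of radius $N^{-2}$ in $\C^2$. Then $f_N\le F$, and derivatives of $F$ of order $j$ are $O(N^{2j})$. The mean of $f_N$ over a shifted torus is a bounded convex function of the imaginary shift, on a ball of radius $\gg1/N$. Hence $F$ has mean $L_N+O(1/N)$ on the real torus. Subadditivity gives, for $p=(z,\zeta)$,
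\[
u_K(p)\le\frac1K\sum_{j<K}u_N(S^jp)+O(N/K)\le\frac1K\sum_{j<K}F(S^j\re p)+O(1/N).
\]
By van der Corput's inequality with $K^{1/3}$ shifts, the average of a nontrivial character $\e^{imz+2\pi il\zeta}$ along this real orbit is $\ll(|m|+|l|)K^{-1/6}$. So the last average differs from the mean of $F$ by $O(N^8K^{-1/6})$.
\end{proof}

By (b), there is $c_0>0$ such that eventually $L_1\ge3c_0$. Write $N'=N^{600}$. Call $N$ \emph{good} if
\begin{gather*}
L_N-L_{2N'}\le3N^{-1/2},\qquad L_{N^{10}}-L_{2N'}\le N^{-17/2},\\
L_{N'}-L_{2N'}\le (N')^{-1/2}.
\end{gather*}
We claim that if $N$ is large and good and $L_N\ge c_0$, then $N'$ is good.

Let $K\in\{N',2N'\}$. Lemma~\ref{upper} at scale $N^{10}$ and Markov's inequality show that $\{u_K<L_K-1/N\}$ has measure $\ll N^{-15/2}$. Consider any real box with half-sides $r=N^{-3}/20$ in $z$ and $r/K$ in $\zeta$. Since $\omega\in\mathcal D_\delta$, its images under $S^j$, $0\le j\le K/N$, have disjoint projections to the $\zeta$-axis. Their total measure is $\gg N^{-7}$. Also $u_K\circ S^j=u_K+O(1/N)$ for these $j$. Thus the box contains a point where $u_K\ge L_N-O(N^{-1/2})$.

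On the concentric polydisc of twice the size we have $f_K\le L_N+O(1/N)$, by Lemma~\ref{upper}. Apply Lemma~\ref{cartan}(ii) and cover the torus by such boxes. We find that $|u_K-L_N|\le c_0/100$ outside a set of measure $\ll\exp(-c\sqrt{c_0}N^{1/4})$.

We may therefore apply Lemma~\ref{AP} to the matrices $B_{N'}\circ S^{jN'}$ outside a negligible set. Integration gives
\[
L_K=2L_{2N'}-L_{N'}+O(N'/K)
\]
for all multiples $K$ of $N'$ up to $2(N')^{600}$. The three inequalities for $N'$ follow, which proves the claim.

For fixed $K$, hypotheses (a)--(c) and Lemma~\ref{AP} give $L_K-L_1\to0$. Hence every fixed large $N$ is eventually good, with $L_N\ge2c_0$. Iterating the claim yields $\lim_KL_K\ge L_N-4N^{-1/2}$. Since $\lim_KL_K\le L_1$ and $N$ is arbitrary, the proposition follows.\qed

\subsection{Barriers}
From now on we work along a sequence of parameters, and pass to subsequences when convenient. Put
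\[
\alpha_n=wn,\qquad s=\lambda/\sqrt w .
\]
We only need $|\alpha_n|\le8\pi$, $|\im z|\le1$ and $|\zeta|\le2$. In this range $\im\theta_n$ is bounded and $\theta_{n+1}-\theta_n=\alpha_n+O(w)$. All upper bounds for norms will be uniform in this range. For lower bounds we fix an arbitrary sequence of real $\zeta\in[0,1]$ and vary $z$. Convergence in measure in $z$ for every such sequence implies convergence in measure on the torus.

For an interval $I$ with endpoints $p,q$, let $T(I)$ be the product of the $A_n$ with $\alpha_n\in I$. Put $d(I)=d(p,q)=d(q,p)=\log\|T(I)\|$, and
\[
D(p,q,r)=d(p,q)+d(q,r)-d(p,r).
\]
Changing an endpoint by boundedly many sites changes $d$ by $O(1)$, which we ignore. A matrix $M\in SL_2(\C)$ moves the base point of hyperbolic $3$-space by $2\log\|M\|$. Gromov's four-point inequality~\cite[III.H.1]{BH} therefore gives
\begin{equation}\label{gromov}
D(p,q,r)\ge\min\{D(p,q,p'),D(p',q,r)\}-O(1).
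\end{equation}
In particular, for $p_1<p_2<p_3<p_4$ and $\Lambda\to\infty$ we have the implication
\begin{equation}\label{chain}
\begin{gathered}
D(p_1,p_2,p_3),\ D(p_2,p_3,p_4)=o(\Lambda),\quad d(p_2,p_3)\gg\Lambda\\
\Longrightarrow\quad d(p_1,p_4)=d(p_1,p_2)+d(p_2,p_3)+d(p_3,p_4)+o(\Lambda).
\end{gathered}
\end{equation}

In each case below we shall have a scale $\Lambda\to\infty$ and an ordered family of points, which may move along the sequence. The intervals between them will have additive \emph{masses} $\ell(I)\ge0$, constant along the sequence, such that
\[
d(I)\le(\ell(I)+o(1))\Lambda.
\]
Call $I$ \emph{tight} if $d(I)/\Lambda\to\ell(I)$ in $L^1$ on the circles $\im z=y$, uniformly for $|y|\le1/2$. By Lemma~\ref{cartan}(i), it suffices that $d(I)/\Lambda\to\ell(I)$ along one sequence of points with $|\im z|\le1/2$. Subintervals of tight intervals are tight. If two consecutive sweeps have positive mass and their union is tight, then Proposition~\ref{criterion} applies.

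Call $I$ a \emph{barrier} if $d(I)/\Lambda\to\ell(I)>0$ uniformly in $z$. An interval containing barriers (or tight intervals) of mass arbitrarily close to its own is a barrier (or is tight).

For a barrier and real $z$, let $\operatorname{in}(z)\in\R P^1$ be the direction most expanded by $T(I)$, and let $\operatorname{out}(z)$ be its image. The loop $z\mapsto T(I)$ is contractible in $SL_2(\R)$, as one sees by shrinking $\lambda$. So $\operatorname{in}$ and $\operatorname{out}$ have the same degree, which we call the \emph{label} of $I$. Nested barriers have equal labels. Indeed, barriers with a common left or right endpoint have the same $\operatorname{in}$ or $\operatorname{out}$ respectively, up to $o(1)$.

\begin{lem}\label{join}
Let $I_1,I_2,I_3$ be consecutive intervals with union $I$.
\begin{enumerate}
\item[(i)] If $I_1,I_3$ are barriers with different labels, then for some real $z$ we have $d(I)\ge d(I_1)+d(I_3)-d(I_2)$. If also $\ell(I_2)=0$, then $I$ is tight.
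\item[(ii)] If $I_1\cup I_2$ and $I_2\cup I_3$ are tight and $\ell(I_2)>0$, then $I$ is tight.
\end{enumerate}
\end{lem}
\begin{proof}
The circle maps $T(I_2)\operatorname{out}_{I_1}$ and $\operatorname{in}_{I_3}$ have different degrees, so they agree somewhere. This proves (i). Part (ii) follows from~\eqref{chain}.
\end{proof}

\subsection{The local models}
Barriers are found by freezing the slope. Let $Q(\tau)$ be a traceless trigonometric polynomial with values in $2\times2$ matrices. For $a\ne0$ let $\gamma(a)\ge0$ be the growth exponent of the periodic system
\begin{equation}\label{frozen}
\psi'(t)=Q(\tau+at)\psi(t).
\end{equation}
It is independent of $\tau$, even for complex $\tau$, because the monodromy matrices are conjugate. A \emph{gap} is a component of $\{a\ne0:\gamma(a)>0\}$. Our systems will preserve a real plane when $\tau$ is real. The label of a gap is the degree of the growing Floquet direction in this plane, as a function of $\tau$.

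\begin{lem}\label{zone}
Let $g\to0$ and $\Lambda=g^2/w\to\infty$. Write $\alpha=\alpha_*+ag$ and $\tau_n=\theta_n-n\alpha_*$. Suppose that for bounded $a$ a change of basis turns $A_n$ into $I+g(Q(\tau_n)+F_n)$. Assume that the bases are independent of $z,\zeta$ and have distortion $\e^{o(\Lambda)}$, that $F_n$ is bounded, and that $g\sum F_n\to0$ uniformly over intervals of at most $1/g$ sites.

Then $\int_{a_1}^{a_2}\gamma(a)\,da$ is a mass for $a_1\le a\le a_2$. Every bounded interval in the closure of a gap is a barrier with the label of that gap.
\end{lem}
\begin{proof}
Fix $t_0$. Over $t_0/g$ steps, $\tau_n$ differs from a linear function of slope $ag$ by $o(1)$. By partial summation and Gronwall's inequality, the product over these steps differs by $o(1)$ from the fundamental matrix of~\eqref{frozen} on $[0,t_0]$. For large $t_0$ the latter has norm at most $\e^{(\gamma(a)+\eta)t_0}$, locally uniformly in $a\ne0$. The range $|a|\le\eta$ contributes $O(\eta\Lambda)$ trivially. This proves the upper bound.

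On a compact subset of a gap the two Floquet directions are uniformly transverse. For large $t_0$ the products preserve narrow cones about the growing direction and expand them by at least $\e^{(\gamma(a)-\eta)t_0}$. This gives the lower bound and the label. It also shows that any vector at a fixed angle from the decaying direction grows at the full rate.
\end{proof}

We need two particular systems:
\[
Q_1=\mat01{-h-2\cos\tau}0,\qquad Q_2=\mat{\cos\tau}h{-h}{-\cos\tau}.
\]

\begin{lem}\label{gaps}
Consider $Q_1$ with $h>-2$, or $Q_2$ with $h>0$. The gaps in $(0,\infty)$ are locally finite, and there is at least one with nonzero label. The absolute values of their labels increase strictly as $a$ decreases. The reflection $a\mapsto-a$ preserves $\gamma$ and negates labels. The union of the gaps is bounded and no label is zero, with one exception: $Q_1$ with $h<0$ has gaps $\pm(a_0,\infty)$ of label zero.
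\end{lem}
\begin{proof}
The assertion on reflection follows from the evenness of the cosine. For $Q_1$ we are considering the Mathieu operator $-a^2\partial_\tau^2-2\cos\tau$ at energy $h$. Its $m$th gap is open and has label $\pm m$; see~\cite{MW}. By the min-max principle, all band edges increase strictly with $a>0$ and tend to $-2$ as $a\to0$. As $a\to\infty$, the lowest edge tends to $0$ and the others tend to infinity. This proves the assertions for $Q_1$.

For $Q_2$ put $\mu=1/a>0$. Use $\tau$ as the variable and write solutions as $r(\cos\frac\vartheta2,-\sin\frac\vartheta2)$. Then
\[
\vartheta'=2\mu(h-\cos\tau\sin\vartheta),\qquad(r^2)'=2\mu r^2\cos\tau\cos\vartheta.
\]
Let $\vartheta_\pm$ be the values at $\tau=\pi/2$ of the solutions with $\vartheta(0)=\pm\pi/2$. The symmetries $\vartheta(\tau)\mapsto\pi-\vartheta(-\tau)$ and $\vartheta(\tau)\mapsto-\vartheta(\pi-\tau)$ come from linear reflections of the solution space. The square of their product is minus the monodromy or its inverse. The trace of the product is $\pm2\sin\frac{\vartheta_++\vartheta_-}2/\sin\frac{\vartheta_+-\vartheta_-}2$. So the gaps are given by $\sin\vartheta_+\sin\vartheta_->0$.

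In a gap, the integer $m=\lfloor\vartheta_+/\pi\rfloor+\lfloor\vartheta_-/\pi\rfloor+1$ is odd. The flow over $[0,\pi/2]$ maps one of $[-\pi/2,\pi/2]$ and $[\pi/2,3\pi/2]$ strictly between two consecutive multiples of $\pi$. By the second symmetry, the flow over $[0,\pi]$ maps that interval into its translate by $m\pi$. The equation is invariant under $(\tau,\vartheta)\mapsto(\tau+\pi,\vartheta+m\pi)$, so the label has absolute value $|m|$.

We show that $\vartheta_\pm$ cross $\pi\Z$ only upwards as $\mu$ increases. The variational equation gives
\[
\mu\,r(\pi/2)^2\,\partial_\mu\vartheta_\pm=\int_0^{\pi/2}r^2\vartheta'\,d\tau.
\]
At a zero of $\vartheta'$ in $(0,\pi/2)$ we have $\vartheta''=2\mu\sin\tau\sin\vartheta>0$. So the integral is positive, unless $\vartheta$ starts at $\pi/2$ and first decreases. In that case $\vartheta$ stays positive. If $\vartheta_+\in\pi\Z$, then $\vartheta$ returns to $\pi/2$ and increases afterwards. During the excursion below $\pi/2$ the function $r$ increases, so the ascent contributes more than the descent. The integral is again positive.

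Hence $m$ is nondecreasing in $\mu$ and jumps at each end of a gap. It vanishes for small $\mu$. Finally, $\vartheta_-$ eventually reaches $0$. At that value of $\mu$ we have $\vartheta_+<\pi$, by comparison with the equation having $-\cos\tau$ in place of $\cos\tau$. So a gap with $m=1$ occurs.
\end{proof}

\begin{lem}\label{cross}
If $Q$ in Lemma~\ref{zone} is one of the systems in Lemma~\ref{gaps}, then every interval $|a|\le a_1$ is tight.
\end{lem}
\begin{proof}
We denote points by their coordinate $a$. By Lemmas~\ref{join} and~\ref{gaps}, $[0,a_1]$ and $[-a_1,0]$ are tight. If there is an innermost gap, Lemma~\ref{join} also joins it to its mirror image, and we are done.

Otherwise take a gap $(b,b')$ close to $0$, of mass $\ell_0>0$. Lemma~\ref{join}(i) gives a real $z$ with $d(-b',b')+d(-b,b)\ge(2\ell_0-o(1))\Lambda$. So along a subsequence there is $q\in\{b,b'\}$ with $d(-q,q)\ge(\ell_0-o(1))\Lambda$ at a real point. By subharmonicity, $d(-q,q)\ge\ell_0\Lambda/2$ on a subset of $|\im z|\le1/2$ of area $\gg1$.

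Choose $z$ in this subset at which both $d(0,\pm a_1)$ equal $(\ell(0,a_1)+o(1))\Lambda$. Then
\begin{gather*}
D(\pm a_1,0,\pm q)=(2\ell(0,q)+o(1))\Lambda,\\
D(-q,0,q)\le(2\ell(0,q)-\ell_0/2+o(1))\Lambda.
\end{gather*}
Two applications of~\eqref{gromov} force $D(-a_1,0,a_1)\le2\ell(0,q)\Lambda$. Since $\ell(0,b')$ is arbitrarily small, Lemma~\ref{cartan}(i) proves tightness.
\end{proof}

We next treat the nonresonant slopes. For $0<k\le\pi/2$ introduce coordinates $\psi^\pm$ by
\[
(u_n,u_{n-1})=\psi^+\e^{ikn}(1,\e^{-ik})+\psi^-\e^{-ikn}(1,\e^{ik}).
\]
Real solutions have $\psi^-=\overline{\psi^+}$. The matrix $A_n$ becomes $I+X_n$, where
\begin{equation}\label{X}
X_n=i\,\frac{V_n-E+2\cos k}{2\sin k}\mat1{\e^{-2ikn}}{-\e^{2ikn}}{-1}.
\end{equation}

\begin{lem}\label{nonres}
Let $E=2\cos k$ and $g=\lambda/\sin k\to0$, with $k\gg g$ and $w\le g^2$. Put $\Delta(\alpha)=\dist(\alpha,\{0,\pm2k\}+2\pi\Z)$. Let $R$ be large. On an interval where $\Delta\ge Rg$, the product of the $I+X_n$ differs from a rotation $\operatorname{diag}(\e^{i\phi},\e^{-i\phi})$, independent of $z$, by at most
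\[
\exp\bigl(Cg^2w^{-1}R^{-1/2}\bigr)-1.
\]
\end{lem}
\begin{proof}
Write $X_n=\sum_\nu X^\nu\e^{i\Phi_\nu(n)}$. The phases are $\pm\theta_n+2jkn$ with $|j|\le1$, and their frequencies are $\xi_\nu=\pm\alpha_n+2jk$. Put $Y_n=\sum_\nu X^\nu\e^{i\Phi_\nu}/(\e^{i\xi_\nu}-1)$. Then $Y_n\ll g/\Delta$ and $Y_{n+1}-Y_n=X_n+O(gw/\Delta^2)$. Hence
\[
(I+Y_{n+1})^{-1}(I+X_n)(I+Y_n)=I+X_nY_n+O(g^3/\Delta^2).
\]
The nonoscillating part of $X_nY_n$ is $\sum_\nu X^{-\nu}X^\nu/(\e^{i\xi_\nu}-1)$. The matrices $X^{-\nu}X^\nu$ are real and diagonal, and their sum vanishes because $X_n^2=0$. Since $\re(\e^{i\xi}-1)^{-1}=-1/2$, this part is imaginary. It generates the rotation.

The other terms have size $O(g^2/\Delta)$, and phases $\pm2kn$ or $\pm2\theta_n+2jkn$. We remove them by a second conjugation of the same kind. For the phases $\pm2kn$ we divide by $\e^{\pm2ik}-1$; the error is $O(g^3/\Delta^2)$, because $k\gg g$. For a frequency $\xi=\pm2\alpha_n+2jk$ we divide by $\e^{i\xi}-1+g$; the additional error is
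\[
\ll\frac{g^3}{\Delta\,(\dist(\xi,2\pi\Z)+g)}.
\]
By Cauchy--Schwarz, the errors have sum $\ll g^2w^{-1}R^{-1/2}$. Both conjugations are $I+O(1/R)$ at the endpoints.
\end{proof}

\subsection{Energies away from the edges}\label{interior}
We first describe the limit near $E=0$ when $s$ stays bounded. For $\alpha_*\in\pi\Z$ we have
\begin{equation}\label{vertex}
\theta_n=z_*+n\alpha_*+t_n^2/2,\qquad t_n=\sqrt w(n+\zeta)-\alpha_*/\sqrt w,
\end{equation}
where $z_*=z+\alpha_*\zeta-\alpha_*^2/(2w)$. Put $h=E/(2\lambda)$. Use~\eqref{X} with $k=\pi/2$, and write $\psi^\pm=\e^{\pm i\pi/4}(v_1\pm iv_2)$. The terms containing $(-1)^n$ average out by partial summation. So, for bounded $s,h,t$ and $\lambda\to0$, the products are uniformly approximated by the fundamental matrices of
\begin{align}
d\psi^\pm/dt&=\pm is\bigl(\cos(z_*+t^2/2)-h\bigr)\psi^\pm&&(\alpha_*\in2\pi\Z),\label{rot}\\
dv/dt&=sQ_2(z_*+t^2/2)v&&(\alpha_*\in\pi+2\pi\Z).\label{dirac}
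\end{align}
We say that $s\to\infty$ \emph{slowly} if $s\to\infty$, $\lambda\le\e^{-s}$, and these approximations hold up to a factor $I+o(1)$, uniformly for $0\le h\le1$ and for subintervals of $|t|\le s^7$.

\begin{prp}\label{inner}
Suppose that $\omega\in\mathcal D_\delta$, $s\to\infty$ slowly, $E\ge0$ and $(2-E)/\lambda\to\infty$. Then $L(E)\gg\lambda\sqrt\omega$ along a subsequence.
\end{prp}
\begin{proof}
We verify the hypotheses of Proposition~\ref{criterion} with $\sigma=0$ and some $\Lambda\ge s$. Put $b=\log(1/h)$, allowing $b=\infty$. Along a subsequence, one of four cases occurs.

\smallskip\noindent\emph{Case 1: $h\to\infty$.}
Let $E=2\cos k$, $g=\lambda/\sin k$ and $\Lambda=g^2/w$. The mutual distances of $0,\pm2k$ modulo $2\pi$, divided by $g$, tend to infinity. So Lemma~\ref{zone} applies at each of these points. At $0$ we have $Q=i\cos\tau\operatorname{diag}(1,-1)$ and $\gamma=0$. At $\pm2k$ we have
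\[
Q=\frac i2\mat0{\e^{\pm i\tau}}{-\e^{\mp i\tau}}0.
\]
This system has constant coefficients in a frame rotating by $\pm\tau/2$. It has $\gamma(a)=\frac12\sqrt{(1-a^2)_+}$, and its Floquet directions remain transverse at $a=0$. The proof of Lemma~\ref{zone} shows that $|a|\le1$ is a barrier with label $\pm1$.

By Lemma~\ref{nonres} with $R\to\infty$, the intervals between these barriers have mass zero. The labels alternate, so Lemma~\ref{join} shows that two sweeps are tight.

\smallskip\noindent\emph{Case 2: $h$ has a finite positive limit.}
Take $g=\lambda$ and $\Lambda=s^2$. At $\alpha_*=0$ we again have $\gamma=0$. At $\alpha_*=\pi$ the system is $Q_2$, and Lemma~\ref{cross} applies. The outermost barriers of consecutive sweeps have opposite nonzero labels. By Lemma~\ref{nonres}, the interval between them has mass zero. Apply Lemma~\ref{join}.

\smallskip\noindent\emph{Case 3: $b\to\infty$ and $b=o(s)$.}
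Take $\Lambda=s^2/b$. By Lemma~\ref{nonres} with $R=b^4$, only the ranges $|t|\le sb^4$ in~\eqref{rot} and~\eqref{dirac} matter. The Fresnel integrals are bounded, so~\eqref{rot} contributes $O(s)=o(\Lambda)$.

In~\eqref{dirac} write $t=as/b$. The substitution $v(t)\mapsto(v_2(-t),v_1(-t))$ preserves the equation, so we consider $a>0$. The range $a\le\eta$ contributes $O(\eta\Lambda)$. For $a\ge\eta$, deform the path of integration so that $\tau=z_*+t^2/2$ is real. The connecting segments contribute $O_\eta(b)=o(\Lambda)$. We obtain
\[
dv/d\tau=\mu Q_2(\tau)v,\qquad\mu=s/\sqrt{2(\tau-z_*)}.
\]
On each half-period $[j\pi,(j+1)\pi]$ we have $\mu=(1+o(1))b/a$. If $P$ is a primitive of $\mu\cos\tau$, conjugation by $\operatorname{diag}(\e^P,\e^{-P})$ leaves only the off-diagonal coefficients $\pm h\mu\e^{\mp2P}$.

For $a\ge5$, integration by parts gives a primitive with $|P|\le b/4$. This range therefore contributes $O(b+\e^{-b/2}s^2b^4)=o(\Lambda)$.

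For $\eta\le a\le5$, expand the matrix of a half-period in iterated integrals. The term of order zero has norm $\e^{o(b)}$. By Laplace's method, one entry of the first-order term has modulus $\e^{(2/a-1+o(1))b}$, and the other is at most $\e^{-b+o(b)}$. The variation of $\re P$ is $(2/a+o(1))b$, so the remaining terms have sum at most $\e^{(2/a-2+o(1))b}$.

The logarithm of the norm is thus at most $((2/a-1)_++o(1))b$. For $a\le2-\eta$, the lower left and upper right entries dominate alternately, so this bound is attained by the product. An interval of length $da$ contains about $(s/b)^2a\,da/\pi$ half-periods. Hence the mass has density $(2-|a|)_+/\pi$, and $[-2,0]$ and $[0,2]$ are barriers.

Their labels are opposite by the reflection symmetry. They are odd, because replacing $z_*$ by $z_*+\pi$ rotates the system by a right angle. Lemma~\ref{join} applies as in Case 1.

\smallskip\noindent\emph{Case 4: $b/s\to\beta\in(0,\infty]$.}
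Take $\Lambda=s$. By Lemma~\ref{nonres} with $R=s^6$, the products outside the ranges $|t|\le s^7$ are rotations independent of $z$, up to $o(1)$. Equation~\eqref{rot} contributes a factor of norm $\e^{O(s)}$, which is a rotation for real $z_*$.

Let $M(z_*)$ be the fundamental matrix of~\eqref{dirac} on $[-s^7,s^7]$, and put
\[
p(t)=\int_0^t\cos(z_*+r^2/2)\,dr,\qquad p(\infty)=\sqrt{\pi/2}\,\cos(z_*+\pi/4).
\]
In the expansion of $M$ in powers of $h$, the $j$th term is diagonal for even $j$ and antidiagonal for odd $j$. Up to sign its two entries are
\[
(sh)^j\int_{t_1<\dots<t_j}\exp\Bigl(\pm s\sum_{l=0}^j(-1)^l\bigl(p(t_{l+1})-p(t_l)\bigr)\Bigr)dt_1\cdots dt_j,
\]
where $t_0=-s^7$ and $t_{j+1}=s^7$. Let $G_j^\pm$ be the maximum of the real part of the signed sum over $-\infty=t_0\le\dots\le t_{j+1}=\infty$. We have $p'\ll1$ and $p(t)-p(\pm\infty)\ll1/|t|$ as $t\to\pm\infty$. Splitting at $|t|=\sqrt{j+1}$ gives $G_j^\pm\ll\sqrt{j+1}$. It follows that $\log\|M\|\ll s$, which is hypothesis (a). It also follows that the terms beyond a fixed index have exponentially small sum.

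For real $z_*=x$ the integrands are positive. So for finite $\beta$ the entries of the $j$th term have modulus $\exp(s(G_j^\pm(x)-j\beta+o(1)))$. We claim that for almost every $x$ the exponents belonging to different $j$ are different.

The function $p$ is odd, so each $G_j^\pm(x)$ is an integer combination of $p(\infty)$ and finitely many critical values $p(\sqrt{2(x_l-x)})$, where $x_l\in\pi/2+\pi\Z$. There are countably many such combinations. Each critical value is $\sqrt{x_l-x}$ times an entire function of $x$. Suppose that a combination is constant on a set of positive measure. Continue this identity once around all its branch points, and add the result to the original identity. We find that a multiple of $p(\infty)$ equals the constant, which must therefore be zero. Since $\beta\ne0$, the claim follows.

Thus for almost every $x$ a single term dominates the series by an exponential factor. For $\beta=\infty$ this is the term $j=0$. The exponent of the dominating term is at least $2|p(\infty)|>0$. Since $\det M=1$, its two entries cannot both have this exponent. So a single entry of $M$ dominates, and $s^{-1}\log\|M\|$ has a positive limit. This proves (b). It also shows that the singular directions of $M$ tend to the coordinate axes.

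Between the matrices $M$ of two consecutive sweeps stands, up to $o(1)$, a rotation by
\[
\sqrt{2\pi}\,s\cos(z+\phi_1)+\phi_2,
\]
where $\phi_1,\phi_2$ are independent of $z$. This angle lies within $\eta$ of $\frac\pi2\Z$ on a set of measure $O(\eta)+o(1)$. Outside this set and a further set of measure $o(1)$, the defect in (c) is $O(\log(1/\eta))=o(s)$. This proves (c).
\end{proof}

For $E=0$ the matrix $M$ is diagonal, and Proposition~\ref{criterion} gives $L(0)=(2/\pi+o(1))\lambda\sqrt\omega$ as $s\to\infty$ slowly.

\subsection{The band edges}
Near $E=2$, two neighbouring barriers can both have label zero. Cancellation between them would require an eigenvalue that does not move with the phase. The next lemma excludes this.

\begin{lem}\label{virial}
There is an absolute constant $\Lambda_0$ with the following property. Let $\Lambda\ge\Lambda_0$ and $x\in[2.1,2.2]$. Consider
\[
-\Lambda^{-1}\partial_t^2+W,\qquad W=2-2\cos(x+t^2/2),
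\]
on $\R$, or with Dirichlet conditions on an interval containing $[-3,3]$. Every eigenvalue $\mu<2$ satisfies $\partial_x\mu<0$. Moreover, $\Lambda\partial_x\mu\to-\infty$ uniformly as $\mu\to0$.
\end{lem}
\begin{proof}
On $\R$ the essential spectrum is $[2,\infty)$, since the Fresnel integrals converge. So $\mu$ is simple and isolated. Let $u$ be a normalized real eigenfunction. Put $v=\chi u$, where $\chi$ is smooth, vanishes on $|t|\le1/2$ and equals $1$ on $|t|\ge1$. Let $Y=\int v'^2/t^2$. Hardy's inequality gives $\int v^2/t^4\le4Y/9$.

On $|t|\le2$ we have $W-\mu\ge0.9$. By the maximum principle,
\[
\int_{|t|\le1}(u^2+u'^2)\ll\e^{-c\sqrt\Lambda}\int_{1\le|t|\le2}u^2\ll\e^{-c\sqrt\Lambda}Y.
\]
Multiply the equation for $v$ by $2v'/t-v/t^2$ and integrate. We have $\partial_tW/t=\partial_xW$, and the boundary terms are nonpositive. This gives
\[
\Lambda\partial_x\mu=\Lambda\int u^2\,\partial_xW\le-2Y+3\int\frac{v^2}{t^4}+O\bigl(\Lambda\e^{-c\sqrt\Lambda}Y\bigr)\le-Y/2.
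\]

On each period in the variable $\tau=x+t^2/2$ we have
\[
\int u^2\,d\tau\le\eta\int(\partial_\tau u)^2\,d\tau+C_\eta\int Wu^2\,d\tau.
\]
For $|t|\ge1$, the factor $|dt/d\tau|$ varies by a bounded ratio on each period. Summing gives $1\ll\eta Y+C_\eta\mu$. Hence $Y\to\infty$ as $\mu\to0$.
\end{proof}

We also need a replacement for Lemma~\ref{nonres}. Let $E=2+\eps$ with $|\eps|\ll\lambda$, let $w\le\lambda^2$, and put
\[
\Lambda=\lambda/w,\qquad\rho(\alpha)=\frac{\lambda}{2-2\cos\alpha},\qquad\Omega=\eps-2\lambda\rho.
\]

\begin{lem}\label{outer}
Fix $0<\eta<1$ and a sufficiently large $R$. Let $I$ be an interval at distance at least $R\sqrt\lambda$ from $2\pi\Z$ and at least $R\lambda$ from $\pi+2\pi\Z$. Then
\begin{equation}\label{outerbound}
d(I)\le\frac1w\int_I\sqrt{\Omega_+}\,d\alpha+O(\sqrt\eta\,\Lambda)+O_\eta\Bigl(\frac\Lambda R+\frac{|\eps|}w\Bigr).
\end{equation}
If $\Omega\ge\eta\lambda\rho$ on $I$, there are invariant expanding cones in both directions of time, in which $u_n\ne0$. Equality then holds in~\eqref{outerbound}, without the term $O(\sqrt\eta\,\Lambda)$, and $d$ is additive on $I$ up to $O_\eta(\log(1/\lambda))$.
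\end{lem}
\begin{proof}
Functions of $\alpha$ are evaluated at $\alpha_n$. Put $\kappa=(|\eps|+\lambda\rho)^{1/2}$ and $p_n=1+2\rho\cos\theta_n$. Substitute $u_n=p_nU_n$ and $Z_n=p_{n-1}p_n(U_n-U_{n-1})$. Then
\[
Z_{n+1}-Z_n=q_nU_n,\qquad q_n=p_n\bigl((E-V_n)p_n-p_{n+1}-p_{n-1}\bigr).
\]
Since $p_{n+1}+p_{n-1}-2p_n=-V_n+O(\rho w)$, we get
\begin{equation}\label{q}
q_n=\Omega-2\lambda\rho\cos2\theta_n+O(\kappa^2\rho).
\end{equation}
This formula is also valid near $\alpha=\pi$.

To remove the oscillating term, put $\tilde Z_n=Z_n+\lambda\rho\,U_n\sin(2\theta_n-\alpha_n)/\sin\alpha_n$. Let $m=\max(|\Omega|,\eta\lambda\rho)^{1/2}$, so that $m\asymp_\eta\kappa$. In the coordinates $(mU,\tilde Z)$, one step is
\[
\mat1001+\mat0m{\Omega/m}0+O_\eta(\mathcal E),\qquad\mathcal E=\kappa\rho+\frac{\lambda\rho}{|\sin\alpha|}+\kappa^2.
\]
The error includes the variation of $m$. From the definitions we have
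\[
\mathcal E\ll\kappa/R,\qquad\int_I\mathcal E\,d\alpha\ll\lambda/R+|\eps|.
\]

The norm of one step is at most $1+\frac12|m+\Omega/m|+O_\eta(\mathcal E)$. The middle term equals $\sqrt{\Omega_+}$ where $|\Omega|\ge\eta\lambda\rho$. On the remaining set it is at most $\sqrt{\eta\lambda\rho}$. There $\dist(\alpha,2\pi\Z)$ varies by a bounded ratio, so $\int\sqrt{\lambda\rho}\ll\lambda$ over this set. The changes of coordinates cost $O_\eta(\log(1/\lambda))$. This proves~\eqref{outerbound}.

If $\Omega\ge\eta\lambda\rho$, then $\Omega/m=m$. For large $R$, a fixed narrow cone about $(1,1)$ is invariant, and the component along $(1,1)$ is multiplied by $1+m+O_\eta(\mathcal E)$. The same holds backwards about $(1,-1)$. The remaining assertions follow.
\end{proof}

\begin{prp}\label{edge}
There is an absolute constant $s_0\ge1$ with the following property. Suppose that $\omega\in\mathcal D_\delta$, $\lambda\to0$, $s\ge s_0$ is bounded, and $(2-E)/\lambda$ is bounded above. Then $L(E)\gg\lambda$ along a subsequence.
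\end{prp}
\begin{proof}
We may assume that $s$ converges and that $(2-E)/\lambda\to h\in[-\infty,\infty)$. If $h<-2$, then $E-V_n\ge2+c\lambda$ for all $n$, and $L(E)\gg\sqrt\lambda$ directly.

Let $h\ge-2$. Put $g=\sqrt\lambda$, $\Lambda=\lambda/w$ and $\sigma=\pi$. In the coordinates $(u_n,(u_n-u_{n-1})/g)$, Lemma~\ref{zone} applies at $\alpha_*\in2\pi\Z$ with $Q=Q_1$. For $h>-2$, the intervals $|a|\le a_1$ are tight by Lemma~\ref{cross}. We may assume that $\eps/\lambda^2\to c_*\in[-\infty,\infty]$. Note that $\max\Omega=\Omega(\pi)=\eps-\lambda^2/2$. The trivial bound from~\eqref{q} shows that $|\alpha-\pi|\le R\lambda$ contributes $o(\Lambda)$.

\smallskip\noindent\emph{Case 1: $c_*\le1/2$.}
Here $h\ge0$. The interval between the outermost gaps of consecutive sweeps has mass zero. This follows from Lemma~\ref{nonres} if $h>0$. If $h=0$, it follows from Lemma~\ref{outer}, letting first $R\to\infty$ and then $\eta\to0$. The two labels are opposite and nonzero, so Lemma~\ref{join} and Proposition~\ref{criterion} apply.

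\smallskip\noindent\emph{Case 2: $1/2<c_*<\infty$.}
Here $h=0$. Let $p_0\in(0,\pi)$ be the zero of $\Omega$. By Lemma~\ref{outer}, the only additional mass in $[0,2\pi]$ lies in the barriers $[p_0,\pi]$ and $[\pi,2\pi-p_0]$, both of label zero. Their outer neighbours have nonzero labels. By Lemma~\ref{join}, it suffices to show that their union is tight.

Near $\alpha=\pi$, equations~\eqref{vertex} and~\eqref{q} give the limit equation
\[
U''=s^2\bigl(c_*-\cos^2(z_*+t^2/2)\bigr)U.
\]
In the variable $\sqrt2\,t$ this is the eigenvalue equation of Lemma~\ref{virial}, with $s^2/8$ in place of $\Lambda$, phase $2z_*$ and $\mu=4(1-c_*)<2$. Take $s_0^2\ge8\Lambda_0$. By that lemma, we can fix a real $z_*$ for which there is no nonzero solution in $L^2(\R)$.

Take a real solution of the difference equation in the forward cones of the left barrier, and one in the backward cones of the right barrier. Normalize both at $\alpha=\pi$ in the coordinates $(U,Z/\sqrt w)$. Along a subsequence they converge to solutions of the limit equation. By the expansion in the cones, these decay at $-\infty$ and $+\infty$ respectively. So they are linearly independent.

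The angle between our two solutions at $\alpha=\pi$ is therefore $\e^{-o(\Lambda)}$. Each grows at the full rate through its barrier. Evaluating their Wronskian gives $D(p_0,\pi,2\pi-p_0)=o(\Lambda)$ at this phase. This proves tightness.

\smallskip\noindent\emph{Case 3: $c_*=\infty$.}
If $h=0$, let $p_0\sim\lambda\sqrt{2/\eps}$ be the zero of $\Omega$, and put $p_1=2p_0$, $p_2=3p_0$. If $h<0$, put $p_1=R\sqrt\lambda$ and $p_2=2p_1$ with $R$ large. In both cases $[p_1,p_2]$ is a barrier of label zero, by Lemma~\ref{outer} or Lemma~\ref{zone}.

We claim that $I=[-p_2,p_2]$ is tight. For $h>-2$ this follows from Lemmas~\ref{join}, \ref{cross} and~\ref{outer}.

Suppose that $h=-2$. Then all $a\ne0$ lie in gaps of label zero, so both halves of $I$ are barriers. The Floquet solutions have no zeros. Hence the Dirichlet solutions starting from the two ends of $I$ grow towards $0$ at the full rate.

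If $I$ is not tight, then along a subsequence $d(I)\le(\ell(I)-2c)\Lambda$ for all real $z$, with some $c>0$. The Wronskian of the two Dirichlet solutions is an entry of $T(I)$. So the difference of their Pr\"ufer angles at $0$ lies within $\e^{-c\Lambda}$ of a multiple of $\pi$. By continuity, this multiple is independent of $z$. The difference is monotone in the energy, with derivative of modulus $\gg1$. Therefore a Dirichlet eigenvalue of $H$ on $I$, with index independent of $z$, equals $E+O(\e^{-c\Lambda})$ for all real $z$.

Now $(2+2\lambda-H)/\lambda$ is the finite difference version, with mesh $\sqrt w$, of the operator in Lemma~\ref{virial}. Bounded eigenvalues of equal index of these two operators differ by $O(\lambda)$. To see this, use $n$ as the continuous variable, so that $W'\ll\sqrt\lambda$ and $W''\ll\lambda$ on $I$. The errors of the trapezoidal rule for $u^2$ and $Wu^2$ are
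\[
\ll\lambda\|u\|_2^2+\|u'\|_2^2+\|u\|_2\|u''\|_2,
\]
where $u''$ is taken cell by cell. This is $O(\lambda\|u\|_2^2)$ on the span of the continuous eigenfunctions with bounded eigenvalues. The same holds for linear interpolations of the corresponding discrete vectors. Linear interpolation preserves the kinetic form, and sampling does not increase it. The min-max principle gives the comparison.

We have found an eigenvalue $\mu(z)=o(1)$ of the continuous operator that is constant up to $O(\lambda)$. Since $s$ is bounded, $\lambda=s^2/\Lambda\ll1/\Lambda$. This contradicts the last assertion of Lemma~\ref{virial}, and the claim is proved.

On $[p_1,2\pi-p_1]$ we have $\Omega\asymp\eps$. The cones of Lemma~\ref{outer} continue through $\alpha=\pi$, where the oscillating term in~\eqref{q} is $o(\eps)$. So on this interval $d$ is additive up to $o(\Lambda)$, and $d\asymp\sqrt\eps/w$ on each half of it. Apply~\eqref{chain} successively to the points $\pm p_1,\pm p_2,\pi$ and their translates by $2\pi\Z$. By the claim, $d$ is additive over two sweeps up to $o(\Lambda)$, outside a set of phases of measure $o(1)$. Thus Proposition~\ref{criterion} applies with the larger scale $\sqrt\eps/w$, and gives $L(E)\gg\sqrt\eps\gg\lambda$.
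\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The substitution $u_n\mapsto(-1)^nu_n$, $z\mapsto z+\pi$ shows that $L(-E)=L(E)$. So we may assume $E\ge0$.

Suppose that the theorem fails for some $\delta$. Then for every integer $j\ge s_0$ there is a sequence of parameters with $\omega\in\mathcal D_\delta$ and $\lambda\to0$, along which $s\ge j$ is bounded and
\[
L(E)<\lambda\sqrt\omega/j.
\]
By Proposition~\ref{edge}, we have $(2-E)/\lambda\to\infty$ along each of these sequences.

Choose one term from the $j$th sequence. We take it so far out that $(2-E)/\lambda\ge j$, that $\lambda\le\e^{-s}$, and that the approximations~\eqref{rot} and~\eqref{dirac} hold for $0\le h\le1$ and $|t|\le s^7$ with relative error at most $1/j$. This is possible because $s$ is bounded along that sequence.

Along the chosen terms, $s\to\infty$ slowly, $(2-E)/\lambda\to\infty$ and $L(E)=o(\lambda\sqrt\omega)$. This contradicts Proposition~\ref{inner}.\qed

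\end{document}
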